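\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}
\newtheorem{prop}{Proposition}[section]
\newtheorem{lemma}[prop]{Lemma}
\newtheorem{corollary}[prop]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[prop]{Definition}
\newtheorem{rem}[prop]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\pa}{\partial}
\newcommand{\ep}{\varepsilon}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\diag}{\operatorname{diag}}
\newcommand{\Pg}{\mathcal P}
\newcommand{\Qg}{\mathcal Q}
\newcommand{\Eg}{\mathcal E}
\newcommand{\Og}{\mathcal O}
\newcommand{\Dg}{\mathcal D}

\title{\bf Blow-up for the complex Ginzburg--Landau equation in the critical and supercritical cases:\\ sharp range, stability and classification}
\author{Claude}
\date{Autonomous unpublished manuscript}

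\begin{document}
\maketitle

\begin{abstract}
We consider the complex Ginzburg--Landau equation in any space dimension. For critical and supercritical parameters, we give an explicit necessary and sufficient condition for the existence of a blow-up solution with the generic profile. The condition depends on the dimension. When it holds, the blow-up scale is universal, the profile is stable in $L^\infty$, and we find the optimal rate of convergence. The necessity comes from a classification of the type I blow-up points of ODE type, valid for all parameters. We also construct solutions with a prescribed flat profile, so that single point blow-up occurs for all parameters and in all dimensions.
\end{abstract}

\section{Introduction}

We study the complex Ginzburg--Landau (CGL) equation
\begin{equation}\label{GL}
u_t=(1+i\beta)\Delta u+F(u),\qquad F(u)=(1+i\delta)|u|^{p-1}u,\qquad u(\cdot,0)=u_0\in L^\infty(\R^N,\C),
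\end{equation}
where $p>1$, $N\ge1$ and $\beta,\delta\in\R$. The Cauchy problem is locally well posed in $L^\infty$. If the maximal time $T$ is finite, then $\|u(t)\|_{L^\infty}\to\infty$ as $t\to T$, and we say that $u$ blows up. A blow-up point is a point near which $u$ is unbounded as $t\to T$. We write
\[
m=\frac1{p-1},\quad c=\frac{1+i\delta}{p-1},\quad \kappa=(p-1)^{-m},\quad D=1+\delta^2,\quad \alpha=1-\beta\delta,\quad \gamma=\frac{\delta+p\beta}{p-1},
\]
so that $\kappa(T-t)^{-c}$ solves the ODE $u'=F(u)$.

\begin{definition}
Let $\flat=p-\delta^2-(p+1)\beta\delta$. The parameters are \emph{subcritical} if $\flat>0$, \emph{critical} if $\flat=0$, and \emph{supercritical} if $\flat<0$.
\end{definition}

In the \emph{subcritical} case, Zaag \cite{Z98} and Masmoudi and Zaag \cite{MaZ} constructed a stable solution with a profile $(p-1+b|z|^2)^{-c}$ at the scale $\sqrt{(T-t)|\log(T-t)|}$. Chen, Hou, Nguyen and Wang \cite{CHNW} treated all dimensions.

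In the \emph{critical} case, the same shape appears at the scale $\sqrt{T-t}\,|\log(T-t)|^{1/4}$. This was predicted for $p=3$ by Popp, Stiller, Kuznetsov and Kramer \cite{PSKK}, and proved for $\beta=0$ by Nouaili and Zaag \cite{NZ}. Duong, Nouaili and Zaag \cite{DNZ1} then covered $\beta\ne0$ under the condition $(p-2)\delta^2<p(2p-1)$. Both proofs are written for $N=1$, and neither decides what happens on the rest of the critical curve.

In the \emph{supercritical} case, the closest result is the construction in \cite{DNZ2} of flat profiles for $\beta=0$ and $N=1$. That paper points out that the existence of blow-up for general $(\beta,\delta)$ is open, and that CGL has no analogue of the classification known for the heat equation \cite{FK,HV,FL,V}.

We address all these questions. Let us first describe the generic profile without prescribing its scale.

\begin{definition}\label{defO}
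We denote by $\Og$ the set of all $u_0\in L^\infty(\R^N,\C)$ whose solution blows up at some time $T$ and satisfies, for some $x_0\in\R^N$ and some functions $\theta(t)\in\R$ and $\ell(t)\to+\infty$,
\[
\sup_{z\in\R^N}\Big|(T-t)^{c}e^{-i\theta(t)}u\big(x_0+\sqrt{T-t}\,\ell(t)z,t\big)-(p-1+|z|^2)^{-c}\Big|\to0\quad\mbox{as }t\to T.
\]
\end{definition}

The answer is governed by the numbers
\begin{equation}\label{defK}
K_r=K_0+rJ,\qquad K_0=32D\gamma^2,\qquad J=8D\beta(3\gamma-\beta).
\end{equation}

\begin{theorem}[Sharp range and blow-up profile]\label{th1}
Let $N\ge1$, $p>1$ and $\flat\le0$. Then $\Og\neq\emptyset$ if and only if
\begin{equation}\label{cond}
\flat=0\quad\mbox{and}\quad K_N>0.
\end{equation}
Assume \eqref{cond}, and let
\[
b=\frac{p-1}{\sqrt{2K_N}},\qquad \varphi_0(z)=(p-1+b|z|^2)^{-c},\qquad \nu=-\frac{4N\beta(1+\delta^2)b}{(p-1)^2},
\]
and $\mu$ be the explicit constant \eqref{mu}. For every $u_0\in\Og$, the solution blows up only at $x_0$. Moreover:

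(i) For $t$ close to $T$ and $s=|\log(T-t)|$,
\begin{equation}\label{profile}
\Big\|(T-t)^ce^{-i\Theta(s)}u(\cdot,t)-\varphi_0\Big(\frac{\cdot-x_0}{\sqrt{T-t}\;s^{1/4}}\Big)\Big\|_{L^\infty(\R^N)}\le\frac{C}{\sqrt s},
\end{equation}
where $\Theta(s)=\theta_0+\nu\sqrt s+\mu\log s+O\big((1+|\beta|\log s)/\sqrt s\big)$ for some $\theta_0\in\R$.

(ii) For $x\ne x_0$, $u(x,t)\to u^*(x)$ as $t\to T$, where $u^*\in C^2(\R^N\setminus\{x_0\})$ and
\[
u^*(x_0+x)\sim e^{i\theta_0+i\nu\sqrt{2|\log|x||}}\;|2\log|x||^{i\mu}\Big[\frac{b|x|^2}{\sqrt{2|\log|x||}}\Big]^{-c}\quad\mbox{as }x\to0.
\]
\end{theorem}

\begin{rem}
On the critical curve, $\delta\ne0$, $\gamma\neq0$ and
\begin{equation}\label{tau}
K_N=8D\gamma^2\big(4-N\tau(\tau+3)\big),\qquad \tau:=-\frac\beta\gamma=\frac{(p-1)(\delta^2-p)}{\delta^2+p^2}>-1 .
\end{equation}
Hence $K_N>0$ if and only if
\[
(p-1-\tau_N)\,\delta^2<p\,(p-1+p\,\tau_N),\qquad\mbox{where }\ \tau_N=\tfrac12\big(\sqrt{9+16/N}-3\big).
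\]
For $N=1$ this is the condition of \cite{DNZ1}. That condition is therefore sharp, and the profile does not exist at its endpoint. The range and, when $\beta\ne0$, the constant $b$ change with the dimension. For $p=3$, the range is $\delta^2<15$ if $N=1$, and $\delta^2<\frac32(1+\sqrt{17})\approx7.68$ if $N=2$.
\end{rem}

\begin{rem}
For $\beta=0$ and $\delta^2=p$, we get $b=\frac{(p-1)^2}{8\sqrt{p(p+1)}}$, $\nu=0$ and $\mu=\frac{N\delta}{8p}$. For $N=1$ these are the constants of \cite{NZ}. The error in the $L^\infty$ estimates of \cite{NZ,DNZ1} is $s^{-1/4}$. The rate $s^{-1/2}$ in \eqref{profile} is optimal, already at $x=x_0$ (see Remark \ref{optimal}).
\end{rem}

Every solution with this profile is stable, with no symmetry assumption.

\begin{theorem}[Stability]\label{th2}
Under \eqref{cond}, the set $\Og$ is open in $L^\infty(\R^N,\C)$, and $T$ and $x_0$ are continuous functions of $u_0\in\Og$.
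\end{theorem}

The non-existence part of Theorem \ref{th1} follows from a more general result. Given $T$ and $x_0$, introduce the similarity variables
\begin{equation}\label{sim}
w(y,s)=(T-t)^cu(x,t),\qquad y=\frac{x-x_0}{\sqrt{T-t}},\qquad s=-\log(T-t).
\end{equation}

\begin{theorem}[Classification of type I blow-up points of ODE type]\label{th3}
Let $N\geq 1$, $p>1$ and $\beta,\delta\in\R$. Assume that $w$ is bounded, and that $w(\cdot,s)-\kappa e^{i\theta(s)}\to0$ locally uniformly as $s\to\infty$, for some real function $\theta$. Then one of the following holds.

(a) For some $\theta_0\in\R$ and $C>0$, $|w(y,s)-\kappa e^{i\theta_0}|\le Ce^{-s/10}$ for $|y|\le C^{-1}e^{s/20}$.

(b) $\flat>0$, and there is an orthogonal projector $\Pi\neq0$ such that, locally uniformly in $z$,
\[
e^{-i\theta(s)}w(zs^{1/2},s)\to\kappa\Big(1+\frac{p-1}{4\flat}|\Pi z|^2\Big)^{-c}.
\]

(c) $\flat=0$, and there is an orthogonal projector $\Pi$ of rank $r\ge1$ with $K_r>0$ such that, locally uniformly in $z$,
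\[
e^{-i\theta(s)}w(zs^{1/4},s)\to\kappa\Big(1+\frac{|\Pi z|^2}{\sqrt{2K_r}}\Big)^{-c}.
\]
\end{theorem}

In particular, only (a) is possible in the supercritical case. Our last result shows that (a) occurs at an isolated blow-up point for all parameters.

\begin{theorem}[Flat blow-up for all parameters]\label{th4}
Let $N\ge1$, $p>1$, $\beta,\delta\in\R$ and $k\ge2$. Let $P$ be a real homogeneous polynomial of degree $2k$, positive on $\R^N\setminus\{0\}$, and let $\lambda=\frac14\min(m,\frac1k)$. For every small $T>0$, equation \eqref{GL} has a solution with smooth initial data which blows up at time $T$, only at the origin, and satisfies
\[
\big\|u(\cdot,t)-\kappa\,(T-t+P)^{-c}\big\|_{L^\infty(\R^N)}\le C(T-t)^{-m+\lambda}.
\]
Moreover, $u(x,t)\to u^*(x)$ for $x\ne0$, and $u^*(x)\sim\kappa P(x)^{-c}$ as $x\to0$.
\end{theorem}

\begin{rem}
Every case listed in Theorem \ref{th3} occurs. For (b) and (c), take the solutions of \cite{CHNW} and of Theorem \ref{th1} in dimension equal to the rank of $\Pi$, and add dummy variables. We do not refine case (a), and we do not claim that the solutions of Theorem \ref{th4} are stable. Theorem \ref{th3} does not concern non-constant self-similar solutions, for which we refer to \cite{PS,DS}.
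\end{rem}

Let us describe the method. We use an amplitude and a phase in which the diffusion-free equation is linear. We then follow their Taylor coefficients at the blow-up point. The Hessian $2A(s)$ of the amplitude is the only relevant neutral mode, and in the critical case
\[
A'=-K_0A^3-J(\tr A)A^2+O(|A|^4).
\]
The trace term explains the role of the dimension. The endpoint $K_N=0$ is decided by the sign of the quartic term. Two estimates make this rigorous. The first bounds all derivatives on any ball where $w$ has small oscillation. The second compares the solution with the ODE.

Several ingredients come from earlier work. Amplitude and phase variables are used in \cite{PSKK,CHNW}. The combination of Taylor coefficients with high order energy estimates is due to \cite{HNW,CHNW}. The center manifold point of view goes back to \cite{FK,FL}, and to \cite{FM} for systems. The topological argument, and the use of $(T,x_0)$ as its parameters, are those of \cite{BK,MZ}. For the heat equation, the stability of every solution with the generic profile is proved in \cite{FMZ}.

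The paper is organized as follows. In Section \ref{sformal}, we compute the equation for $A$. In Section \ref{sform}, we state the estimates that justify it. Section \ref{sexist} contains the constructions, followed by the proofs of these estimates. Section \ref{sclass} proves Theorem \ref{th3}, and Section \ref{sfinal} concludes the proofs of Theorems \ref{th1}, \ref{th2} and \ref{th4}. We freely use interior parabolic regularity: a solution is smooth where it does not vanish, and its derivatives there depend continuously on the data.

\section{Formal approach}\label{sformal}

The identities of this section are exact identities between formal power series. They will be used in the proofs.

\subsection{Amplitude and phase}
The function $w$ in \eqref{sim} solves the autonomous equation
\begin{equation}\label{eqw}
\pa_sw=(1+i\beta)\Delta w-\tfrac12y\cdot\nabla w-cw+F(w).
\end{equation}
On a ball where $w\ne0$, we write
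\[
w=\kappa H^{-c}e^{im\psi},\qquad H=m|w|^{1-p}>0,\quad \psi\in\R .
\]
With $\pa_*=\pa_s+\frac12y\cdot\nabla$, the equation for $\log w$, divided by $m$, reads
\begin{multline*}
-(1+i\delta)\frac{\pa_*H-H+1}{H}+i\pa_*\psi=(1+i\beta)\Big[-(1+i\delta)\frac{\Delta H}H+m(1+i\delta)(p+i\delta)\frac{|\nabla H|^2}{H^2}\\
+i\Delta\psi-2im(1+i\delta)\frac{\nabla H\cdot\nabla\psi}H-m|\nabla\psi|^2\Big].
\end{multline*}
We take the real part, and then the imaginary part of the product with $1-i\delta$. This gives
\begin{equation}\label{sys}
\pa_*H=H-1+\Pg,\qquad \pa_*\psi=\Qg,
\end{equation}
where
\begin{align*}
\Pg&=\alpha\Delta H-m\flat\frac{|\nabla H|^2}H+\beta H\Delta\psi-2(\gamma-\beta)\nabla H\cdot\nabla\psi+mH|\nabla\psi|^2,\\
\Qg&=-D\beta\frac{\Delta H}H+D\gamma\frac{|\nabla H|^2}{H^2}+(2-\alpha)\Delta\psi-2mD\frac{\nabla H\cdot\nabla\psi}H+m(\delta-\beta)|\nabla\psi|^2 .
\end{align*}
Every term of $\Pg$ and $\Qg$ contains exactly two derivatives.

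\subsection{Inner expansion}
Let $A$ be a symmetric matrix, and put $\xi=y\cdot Ay$ and $h=1+\xi$. We say that a monomial of degree $d$ in $A$ and $j$ in $y$ has \emph{order} $d-j/2$. We look for a formal solution of \eqref{sys} of the form
\[
H=h+\sum_{j\ge1}H_j(y,A),\quad \psi=\psi(0,s)+\sum_{j\ge1}\psi_j(y,A),\quad A'=\sum_{j\ge1}G_j(A),\quad \pa_s\psi(0,s)=\sum_{j\ge1}\Omega_j(A).
\]
Here $H_j$ and $\psi_j$ are even power series in $y$ of order $j$, $H_j$ has no quadratic term in $y$, and $\psi_j(0,A)=0$. The polynomials $G_j$ and $\Omega_j$ are homogeneous of degrees $j+1$ and $j$.

Two derivatives in $y$ raise the order by one. Hence the equations of order $j$ express
\[
(\tfrac12y\cdot\nabla-1)H_j+y\cdot G_jy\qquad\mbox{and}\qquad \tfrac12y\cdot\nabla\psi_j+\Omega_j
\]
in terms of objects of lower index, and they determine $H_j,G_j,\psi_j,\Omega_j$ uniquely. Uniqueness has two consequences.
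\begin{itemize}
\item $G_j(OAO^T)=OG_j(A)O^T$ for orthogonal $O$. Thus $G_j(A)$ acts as a scalar on each eigenspace of $A$.
\item If $A=\diag(\tilde A,0)$ with $\tilde A$ of size $r$, then $G_j(A)=\diag(G_j(\tilde A),0)$, where $G_j(\tilde A)$ is computed in dimension $r$.
\end{itemize}
In particular, $G_3(I)=gI$ for some real number $g$. We also put $\omega=\Omega_2(I)$.

\begin{prop}[The equation of the neutral mode]\label{normal}
We have $G_1(A)=-4m\flat A^2$ and $\Omega_1(A)=-2D\beta\tr A$. If $\flat=0$, then
\[
H_1=-2\alpha\tr A,\qquad G_2(A)=-K_0A^3-J(\tr A)A^2 .
\]
If $\flat=0$ and $K_N=0$, then $g>0$.
\end{prop}

\begin{proof}
Let $\xi_1=y\cdot A^2y$ and $\xi_2=y\cdot A^3y$. Then $|\nabla\xi|^2=4\xi_1$, $\nabla\xi\cdot\nabla\xi_1=4\xi_2$, $\Delta\xi=2\tr A$ and $\Delta\xi_1=2\tr A^2$. The equations of order one are
\[
(\tfrac12y\cdot\nabla-1)H_1+y\cdot G_1y=2\alpha\tr A-4m\flat\frac{\xi_1}h,\qquad
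\tfrac12y\cdot\nabla\psi_1+\Omega_1=-2D\beta\frac{\tr A}h+4D\gamma\frac{\xi_1}{h^2}.
\]
They give $G_1$, $\Omega_1$, the value of $H_1$ when $\flat=0$, and
\begin{equation}\label{psi1}
\psi_1=2D\beta(\tr A)\log h+4D\gamma\,\xi_1/h .
\end{equation}
If $\flat=0$, the amplitude equation of order two is
\[
(\tfrac12y\cdot\nabla-1)H_2+y\cdot G_2y=\beta h\Delta\psi_1-2(\gamma-\beta)\nabla\xi\cdot\nabla\psi_1 .
\]
We have $\psi_1=2D\beta(\tr A)(\xi-\xi^2/2)+4D\gamma(\xi_1-\xi\xi_1)+O(|y|^6)$. Therefore the quadratic parts of $h\Delta\psi_1$ and $\nabla\xi\cdot\nabla\psi_1$ are, respectively,
\[
-8D(\beta+\gamma)(\tr A)\xi_1-32D\gamma\xi_2\qquad\mbox{and}\qquad 8D\beta(\tr A)\xi_1+16D\gamma\xi_2 .
\]
This yields $G_2$. The constants $g$ and $\omega$, and the sign of $g$, are computed in Appendix \ref{app}.
\end{proof}

For $\flat=0$ and $A=aI$, we obtain $a'=-K_Na^3+ga^4+\cdots$. A small positive $a$ can thus tend to zero only if $K_N>0$, and then $a\sim a_*/\sqrt s$ with
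\[
a_*=(2K_N)^{-1/2}.
\]
With this notation, $b=(p-1)a_*$, $\nu=-4NmD\beta a_*$, and the constant $\mu$ of Theorem \ref{th1} is
\begin{equation}\label{mu}
\mu=m\big(\omega a_*^2-4ND\beta g\,a_*^4\big).
\end{equation}

\section{Formulation of the problem}\label{sform}

Let $w$ solve \eqref{eqw} and be nonzero at $y=0$. From now on,
\begin{equation}\label{defA}
A(s)=\tfrac12\nabla^2H(0,s),\qquad \theta(s)=\arg w(0,s)=m\psi(0,s)-m\delta\log H(0,s).
\end{equation}
The lemmas and corollaries of this section are proved in Subsection \ref{stech}.

\subsection{The inner region}

\begin{lemma}[Small oscillation gives derivative bounds]\label{reg}
Given $j_0\geq 1$ and $\lambda_0>0$, there are an integer $n\ge j_0$ and $\eta\in(0,\kappa/2)$ with the following property. Let $L\ge1$ be locally Lipschitz on $[s_0,s_1]$, with $-\frac12\le L'/L\le\frac12-\lambda_0$, and let $\ep=L^{-2}$. Assume that
\begin{equation}\label{osc}
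|w(y,s)-\kappa e^{i\theta(s)}|\le\eta\qquad\mbox{for }|y|\le2L(s),\ s\in[s_0,s_1],
\end{equation}
and that $w(s_0)$ is smooth, with $|\nabla^jw(s_0)|\le M\ep(s_0)^{j/2}$ for $j\le n$, on $|y|\le2L(s_0)$. Then
\begin{equation}\label{der}
|\nabla^jw|+|\nabla^jH|+|\nabla^j\psi|\le C\ep^{j/2}\qquad\mbox{for }1\le j\le j_0,\ |y|\le L(s),\ s\in[s_0,s_1],
\end{equation}
where $C$ depends only on $M$, $j_0$, $\lambda_0$ and the parameters of the equation.
\end{lemma}

Except in Subsection \ref{sflat}, we take $\lambda_0=\frac14$, we let $n$ be the integer given by $j_0=10$, and we fix an $\eta$ which is admissible for both $j_0=10$ and $j_0=n$.

Differentiating \eqref{sys}, we find for $j\ge1$
\begin{equation}\label{transp}
(\pa_*+\tfrac j2-1)\nabla^jH=\nabla^j\Pg,\qquad(\pa_*+\tfrac j2)\nabla^j\psi=\nabla^j\Qg .
\end{equation}
Under \eqref{osc} and \eqref{der}, $|\nabla^j\Pg|+|\nabla^j\Qg|\le C\ep^{j/2+1}$ for $0\le j\le j_0-2$.

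\begin{lemma}[Improved bounds]\label{improved}
In the setting of Lemma \ref{reg}, assume $|L'/L|\le\frac1{20}$. Each of the bounds
\begin{equation}\label{der2}
|\nabla^jH|\le C\ep^{j/2+1}\quad(3\le j\le j_0-2),\qquad|\nabla^j\psi|\le C\ep^{j/2+1}\quad(1\le j\le j_0-2)
\end{equation}
on $|y|\le L(s)$ holds on $[s_0,s_1]$, with a larger constant, provided it holds at $s_0$.
\end{lemma}

\subsection{Decomposition at the blow-up point}
We truncate the formal solution:
\[
H^\sharp=h+H_1+H_2+H_3,\qquad \psi^\sharp=\psi_1+\psi_2+\psi_3,\qquad G^\sharp=G_1+G_2+G_3,\qquad \Omega^\sharp=\Omega_1+\Omega_2+\Omega_3 .
\]
Given a small positive function $\ep(s)$, we measure the distance to it by
\[
R^H_j=\nabla^jH(0,s)-\nabla^jH^\sharp(0,A(s)),\quad R^\psi_j=\nabla^j\psi(0,s)-\nabla^j\psi^\sharp(0,A(s)),\quad Z_j=\ep^{-j/2}\big(|R^H_j|+|R^\psi_j|\big),
\]
with the convention $R_0^\psi=0$. Note that $R^H_2=0$.

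\begin{lemma}[ODEs for the Taylor coefficients]\label{red}
Let $0\le\vartheta\le3$ and $j\geq 0$. Assume that, at some time $s$, $H(0,s)\ge C^{-1}$, $|A|\le C\ep$, and $Z_i\le C\ep^\vartheta$ for $i\le\max(j+2,4)$. Then, at this time,
\begin{gather*}
|(R^H_j)'-(1-\tfrac j2)R^H_j|+|(R^\psi_j)'+\tfrac j2R^\psi_j|\le C\ep^{j/2+1+\vartheta},\\
|A'-G^\sharp(A)|\le C\ep^{2+\vartheta},\qquad|\pa_s\psi(0,s)-\Omega^\sharp(A)|\le C\ep^{1+\vartheta}.
\end{gather*}
\end{lemma}

\begin{corollary}\label{cred}
Assume that $C^{-1}\le H(0,s)\le C$ and that \eqref{der} holds at $y=0$, with $j_0=10$, for all large $s$. Assume also that $\ep\to0$ and $\ep'/\ep\to0$. Then $Z_j=O(\ep^2)$ for $j\le6$, and
\begin{equation}\label{ode}
A'=G^\sharp(A)+O(\ep^5),\qquad\pa_s\psi(0,s)=\Omega^\sharp(A)+O(\ep^4).
\end{equation}
\end{corollary}

\subsection{The outer region}
Away from the blow-up point, we compare the solution with the ODE.

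\begin{lemma}[Comparison with the ODE]\label{comp}
Let $v$ be a bounded solution of \eqref{GL} on $\R^N\times[0,t_1]$, with $t_1<1$. Let $\bar v$ be bounded in $C^2(\R^N)$ and solve $\pa_t\bar v=F(\bar v)$. Let $x_1\in\R^N$ and $0<R\le\infty$, and assume that $|F(v)-F(\bar v)|\le\Lambda(t)|v-\bar v|$ for $|x-x_1|\le R$. Then, for $t\le t_1$ and with $C=C(N,\beta)$,
\begin{multline*}
|(v-\bar v)(x_1,t)|\le Ce^{C\int_0^t\Lambda}\Big[\big\|e^{-|\cdot-x_1|}(v-\bar v)(\cdot,0)\big\|_{L^\infty}\\
+\int_0^t\Big(\|\Delta\bar v\|_{L^\infty}+e^{-R/\sqrt{1-t'}}\|F(v)-F(\bar v)\|_{L^\infty}\Big)dt'\Big].
\end{multline*}
\end{lemma}

\begin{corollary}\label{propag}
Let $w$ be a bounded solution of \eqref{eqw} on $\R^N\times[S,\infty)$. Let $s_j\to\infty$, $y_j\in\R^N$, $\theta_j\in\R$ and $h_0>0$ be such that $w(y_j+\cdot,s_j)-\kappa e^{i\theta_j}h_0^{-c}\to0$ locally uniformly. Then $h_0\ge1$ and, locally uniformly in $\sigma\ge0$,
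\[
w(y_je^{\sigma/2},s_j+\sigma)-\kappa e^{i\theta_j}\big(1+e^\sigma(h_0-1)\big)^{-c}\to0 .
\]
\end{corollary}

We treat the two kinds of profiles together. Let $P$ be a homogeneous polynomial of degree $2k$, positive away from $0$, and let $f=\kappa(1+P)^{-c}$. Define a scale $\ell$ and a rate $\varpi$ by
\[
\begin{array}{llll}
\ell(s)=s^{1/4},&\varpi(s)=s^{-\lambda},&0<\lambda\le\frac12,&\mbox{if }k=1,\\[1mm]
\ell(s)=e^{(\frac12-\frac1{2k})s},&\varpi(s)=e^{-\lambda s},&\lambda=\frac14\min(m,\frac1k),&\mbox{if }k\ge2 .
\end{array}
\]
Let
\[
\Eg(s)=\big\|w(s)-e^{i\theta(s)}f(\cdot/\ell(s))\big\|_{L^\infty(\R^N)},
\]
and let $\Eg_\rho(s)$ be the same norm restricted to $|y|\le\rho\ell(s)$.

\begin{lemma}[The inner region controls the outer region]\label{outer}
For each $\rho>0$, there are $\eta_0,S,C>0$ with the following property. Let $S\le s_0\le s_1$ and $M\ge1$. If $\Eg(s_0)\le M\varpi(s_0)$, and if $\Eg\le\eta_0$ and $\Eg_\rho\le M\varpi$ on $[s_0,s_1]$, then $\Eg\le CM\varpi$ on $[s_0,s_1]$.
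\end{lemma}

\section{Existence}\label{sexist}

\subsection{The critical profile, assuming the technical results}\label{scrit}
We assume \eqref{cond}, and take $P(z)=a_*|z|^2$, $\ell=s^{1/4}$ and $\ep=s^{-1/2}$. We fix $\rho>0$ such that $|f(z)-\kappa|\le\eta/2$ for $|z|\le6\rho$.

We put $B=\sqrt s\,A-a_*I$. By Proposition \ref{normal} and the identity $K_Na_*^2=\frac12$,
\begin{equation}\label{lin}
\tfrac12(a_*I+B)+G_2(a_*I+B)=-\mathcal MB+O(|B|^2),
\end{equation}
where the linear map $\mathcal M$ equals $1$ on scalar matrices and $\frac12+\frac{K_0}{2K_N}$ on traceless matrices. Both eigenvalues are larger than $\frac12$, since $K_0>0$.

\begin{definition}[Prepared data]
A function $w^0\in L^\infty$ is \emph{$M$-prepared at time $s_0$} if it is smooth on $|y|\le3\rho\ell(s_0)$ and satisfies, with $w(s_0)=w^0$ and $\ep=\ep(s_0)$,
\begin{gather*}
\Eg\le M\ep,\qquad|B|\le M\ep,\qquad Z_j\le M\ep^2\ \ (j\le6),\\
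|\nabla^jw^0|\le M\ep^{j/2}\ \ (j\le n),\qquad|\nabla^3H|\le M\ep^{5/2},\qquad|\nabla\psi|\le M\ep^{3/2}\qquad\mbox{on }|y|\le3\rho\ell(s_0).
\end{gather*}
\end{definition}

Such data exist, with $M$ independent of large $s_0$. Indeed, take $H=h+H_1$ and $\psi=\psi_1$ from \eqref{psi1}, with $A=a_*\ep I$. The logarithmic growth of $\psi_1$ is harmless in $\Eg$, because $h^{-m}\log h$ is bounded.

\begin{prop}\label{exist}
For each $M$ and all large $s_0$, every $w^0$ which is $M$-prepared at time $s_0$ belongs to $\Og$, with $|T-1|+|x_0|\le Cs_0^{-1/2}$.
\end{prop}

\begin{proof}
Let $u$ solve \eqref{GL} with $u(0)=w^0$. Constants below may depend on $M$, but not on $s_0$.

\emph{Step 1: the parameters.} Let $\ep_0=\ep(s_0)$. For $d=(d_0,d')\in\R\times\R^N$ with $|d|\le2$, put
\[
T=1-d_0\ep_0^{3/2},\qquad x_0=\frac{\ep_0d'}{2a_*},\qquad w(y,s)=(T-t)^cu(x_0+\sqrt{T-t}\,y,t),\qquad s=s_0+\log\frac T{T-t}.
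\]
Then $w$ solves \eqref{eqw}. If $(H^0,\psi^0)$ corresponds to $w^0$, then
\[
H(y,s_0)=T^{-1}H^0(x_0+\sqrt Ty),\qquad\psi(y,s_0)=\psi^0(x_0+\sqrt Ty).
\]
This changes the Taylor coefficients of order $j\le6$ by $O(\ep_0^{j/2+3/2})$, apart from the constant in $\psi$. Hence, at $s=s_0$, we have $\Eg+|B|\le C\ep_0$ and $Z_j\le C\ep_0^{3/2}$ for $j\le6$. The derivative bounds persist on $|y|\le2\rho\ell$. Moreover,
\[
H(0,s_0)=H^0(0)+d_0\ep_0^{3/2}+O(\ep_0^{5/2}),\qquad\nabla H(0,s_0)=\ep_0^2d'+O(\ep_0^{5/2}).
\]
The vector of the expanding modes, $X(s)=(\ep^{-3/2}R_0^H,\ep^{-2}R^H_1)$, therefore satisfies
\begin{equation}\label{X0}
X(s_0)=d+O(\ep_0^{1/2}).
\end{equation}

\emph{Step 2: reduction to a finite dimensional problem.} Assume that
\begin{equation}\label{trap}
\Eg(s)\le s^{-1/8}\quad\mbox{and}\quad|X(s)|\le1\qquad\mbox{on }[s_0,s_1].
\end{equation}
Lemmas \ref{reg} and \ref{improved}, with $L=\rho\ell$, give \eqref{der} for $j\le10$, together with $|\nabla^3H|\le C\ep^{5/2}$ and $|\nabla\psi|\le C\ep^{3/2}$. In particular, $Z_j\le C$ for $j\le10$. Interpolating between \eqref{der} and the bound on $\Eg$, we see that $|B|$ is as small as we wish when $s_0$ is large.

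The modes $R^H_j$ $(j\ge3)$ and $R^\psi_j$ $(j\ge1)$ are damped at a rate at least $\frac12$, while $R_0^H$ and $R_1^H$ are controlled by \eqref{trap}. Thus Lemma \ref{red} with $\vartheta=0$ gives $Z_j\le C\ep$ for $j\le6$. With $\vartheta=1$, it gives $Z_j\le C\ep^{3/2}$ for $j\le4$. With $\vartheta=\frac32$, it gives
\begin{equation}\label{eqX}
X'=\diag(1,\tfrac12I)X+O(\ep),\qquad A'=G_2(A)+O(\ep^{7/2}).
\end{equation}
By \eqref{lin}, $sB'=-\mathcal MB+O(|B|^2+s^{-1/4})$. Hence $s|B|'\le-\frac12|B|+Cs^{-1/4}$, and $|B|\le Cs^{-1/4}$.

Taylor's formula gives $H=1+y\cdot Ay+O(\ep)$ and $\psi=\psi(0,s)+O(\ep)$ on $|y|\le\rho\ell$. Therefore
\begin{equation}\label{Erho}
\Eg_\rho\le C(\ep+|B|).
\end{equation}
Lemma \ref{outer} now yields $\Eg\le Cs^{-1/4}\le\frac12s^{-1/8}$.

The function $\Eg$ is continuous in $s$, as one sees by writing it in the variable $x$. So the solution exists and satisfies \eqref{trap} until the first time $s_*(d)\in[s_0,\infty]$ at which $|X|\ge1$. By \eqref{eqX}, $|X|'>0$ at that time if $|X|=1$.

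\emph{Step 3: the topological argument.} Suppose that $s_*(d)<\infty$ for all $|d|\le2$. Since $X$ is continuous in $(s,d)$ and the crossing is transverse, $s_*$ is continuous. Thus $d\mapsto X(s_*(d))/|X(s_*(d))|$ maps the ball $|d|\le2$ continuously into the unit sphere. For $|d|=2$, \eqref{X0} shows that $s_*(d)=s_0$, and that this map is homotopic to $d/|d|$. This contradicts degree theory. Hence $s_*(d)=\infty$ for some $d$. Then $\Eg(s)\to0$, and $w^0\in\Og$.
\end{proof}

\subsection{The flat profiles, assuming the technical results}\label{sflat}
Here $\beta$ and $\delta$ are arbitrary, and $k\ge2$, $P$ and $\lambda$ are as in Theorem \ref{th4}.

\begin{prop}\label{flat}
For all large $s_0$, equation \eqref{eqw} has a solution on $[s_0,\infty)$, with smooth data, such that $\Eg(s)+|\theta(s)|\le Ce^{-\lambda s}$.
\end{prop}

\begin{proof}
We use the variable $z=y/\ell(s)$, and put $\ep=\ell^{-2}\le e^{-s/2}$. System \eqref{sys} becomes
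\[
(\pa_s+\tfrac1{2k}z\cdot\nabla_z)H=H-1+\ep\Pg,\qquad(\pa_s+\tfrac1{2k}z\cdot\nabla_z)\psi=\ep\Qg,
\]
where $\Pg$ and $\Qg$ are now computed with $z$-derivatives. Take $\eta$ from Lemma \ref{reg} with $j_0=2k+3$ and $\lambda_0=\frac1{2k}$. Fix $\rho\le\frac12$ such that $|f-\kappa|\le\eta/2$ on $|z|\le2\rho$.

Let $\chi\in C_c^\infty(\R^N)$ equal $1$ on the unit ball. We choose the data
\[
H(s_0)=1+P(z)+\varpi(s_0)\chi(z)\sum_{|\mathbf j|\le2k}d_{\mathbf j}z^{\mathbf j},\qquad\psi(s_0)=0,\qquad|d|\le2 .
\]
Let $\varpi(s)X(s)$ be the vector of the Taylor coefficients of $H-1-P$ at $z=0$ of order at most $2k$. Then $X(s_0)=d$ and $\Eg(s_0)\le C\varpi(s_0)$.

Assume that $\Eg\le\varpi^{1/2}$ and $|X|\le1$ on $[s_0,s_1]$. By Lemma \ref{reg}, $\Pg$ and $\Qg$ are bounded in $C^{2k+1}(|z|\le\rho)$. Since $\frac1{2k}z\cdot\nabla P=P$, we get
\[
X_{\mathbf j}'=\Big(1-\frac{|\mathbf j|}{2k}+\lambda\Big)X_{\mathbf j}+O(\ep/\varpi).
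\]
Therefore $|X|'>0$ whenever $|X|=1$.

Both $\nabla_z^{2k+1}H$ and $\nabla_z\psi$ vanish on $|z|\le\rho$ at time $s_0$. There, both solve an equation of the form $(\pa_s+\frac1{2k}z\cdot\nabla_z+\frac1{2k})\phi=O(\ep)$. Integrating along characteristics, we bound them by $Ce^{-s/2k}$. Taylor's formula gives $\Eg_\rho\le C\varpi$, and Lemma \ref{outer} gives $\Eg\le C\varpi\le\frac12\varpi^{1/2}$.

Step 3 of the previous proof now provides a $d$ for which these bounds hold on $[s_0,\infty)$. Since $\pa_s\psi(0,s)=O(\ep)$ and $H(0,s)=1+O(\varpi)$, we have $\theta(s)=\theta_\infty+O(\varpi)$. It remains to multiply $w$ by $e^{-i\theta_\infty}$.
\end{proof}

\subsection{Proof of the technical results}\label{stech}

\begin{proof}[Proof of Lemma \ref{reg}]
The function $W(z,s)=w(L(s)z,s)$ solves
\[
\pa_sW=\ep(1+i\beta)\Delta W-\lambda_1(s)\,z\cdot\nabla W+\Phi(W),\qquad \Phi(W)=F(W)-cW,
\]
where $\lambda_1=\frac12-L'/L\ge\lambda_0$. On $|z|\le2$, $W$ takes its values in the annulus $||W|-\kappa|\le\kappa/2$, where $\Phi$ is smooth. Let $q=W-\kappa e^{i\theta(s)}$. Let $\chi\in C_c^\infty(|z|<2)$ be nonnegative, radially nonincreasing, and equal to $1$ on $|z|\le1$. For $n\ge2$, put
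\[
E=\int\chi^{2n+2}|\nabla^nq|^2,\qquad E_+=\int\chi^{2n+2}|\nabla^{n+1}q|^2 .
\]

We need two interpolation inequalities of a classical type (compare \cite{KS}). Suppose that nonnegative numbers satisfy $a_j^2\le Ca_{j-1}(a_{j+1}+a_j)$ for $1\le j<l$. Then $\bar a_j=\max_{i\le j}a_i$ satisfies $\bar a_j^2\le C\bar a_{j-1}\bar a_{j+1}$, whence
\[
a_j\le Ca_0^{1-j/l}(a_l+a_0)^{j/l}.
\]
One integration by parts and H\"older's inequality show that the hypothesis holds for
\[
a_j=\|\chi^j\nabla^jq\|_{L^2(|z|<2)}\quad(l=n+1),\qquad\mbox{and for}\qquad a_j=\|\nabla^jq\|_{L^{2n/j}(\chi^{2n+2}dz)}\quad(l=n).
\]
In the second case, the term where the derivative falls on $\chi$ is handled with $\chi^{-1}\in L^{2n}(\chi^{2n+2}dz)$. We conclude that, for every $\epsilon>0$,
\begin{equation}\label{interp}
\int\chi^{2n}|\nabla^nq|^2\le\epsilon E_++C_{n,\epsilon},\qquad\|\nabla^jq\|_{L^{2n/j}(\chi^{2n+2}dz)}\le C_n\eta^{1-j/n}(E^{1/2}+\eta)^{j/n}.
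\end{equation}

We now estimate the three contributions to $\frac12E'$. That of the diffusion is at most
\[
-\ep E_++C_n\ep E_+^{1/2}\Big(\int\chi^{2n}|\nabla^nq|^2\Big)^{1/2}\le C_n,
\]
by \eqref{interp} and $\ep\le1$. That of the transport is at most $-\lambda_0(n-\frac N2)E$ if $n\geq N/2$, because $z\cdot\nabla\chi\le0$. Finally,
\[
|\nabla^n\Phi(W)|\le C_0|\nabla^nq|+C_n\sum|\nabla^{j_1}q|\cdots|\nabla^{j_l}q|,
\]
where $C_0$ does not depend on $n$, and the sum runs over $l\ge2$, $j_i\ge1$ and $j_1+\dots+j_l=n$. By \eqref{interp}, each product has norm at most $C_n\eta(E^{1/2}+1)$ in $L^2(\chi^{2n+2}dz)$. Altogether,
\[
\tfrac12E'\le-\big(\lambda_0(n-\tfrac N2)-C_0-C_n\eta\big)E+C_n .
\]
We choose $n>j_0+\frac N2$ with $\lambda_0(n-\frac N2)\ge C_0+2$, and then $\eta\le1/C_n$. Thus $E$ is bounded, and \eqref{der} follows from Sobolev's inequality.
\end{proof}

\begin{proof}[Proof of Lemma \ref{improved}]
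The backward characteristics $ye^{(s'-s)/2}$ of $\pa_*$ stay in the balls $|y|\le L(s')$. The logarithmic derivative of $\ep^{j/2+1}$ is at most $\frac{j+2}{20}$ in absolute value. This is smaller than $\frac j2-1$ for $j\ge3$, and smaller than $\frac j2$ for $j\ge1$. It suffices to integrate \eqref{transp} along characteristics.
\end{proof}

\begin{proof}[Proof of Lemma \ref{red}]
At $y=0$, $\nabla^j\Pg$ and $\nabla^j\Qg$ are polynomials in $H$, $1/H$ and the derivatives of $H$ and $\psi$. Each monomial contains exactly $j+2$ derivatives. The $i$-th derivatives of $(H,\psi)$ and of $(H^\sharp,\psi^\sharp)$ are $O(\ep^{i/2})$, and they differ by $O(\ep^{i/2+\vartheta})$. Replacing the former by the latter therefore costs $O(\ep^{j/2+1+\vartheta})$.

By construction, $(H^\sharp,\psi^\sharp,G^\sharp,\Omega^\sharp)$ solves \eqref{sys} up to terms of order at least $4$. Their $j$-th derivatives at $0$ are $O(\ep^{j/2+4})$. Since $A'=\frac12\nabla^2\Pg(0)$ and $\pa_s\psi(0,s)=\Qg(0)$, the last two estimates follow.

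For the first one, we subtract the two systems. The only additional error is the differential in $A$ of $\nabla^j(H^\sharp,\psi^\sharp)(0,A)$, applied to $A'-G^\sharp(A)$. It is $O(\ep^{j/2-1}\ep^{2+\vartheta})$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cred}]
We have $Z_j\le C$ for $j\le10$. The modes which are not identically zero are bounded, and their eigenvalues in Lemma \ref{red} have modulus at least $\frac12$. We integrate the damped modes forward and the expanding modes from $+\infty$. As $\ep'/\ep\to0$, the bound $Z_i=O(\ep^\vartheta)$ for $i\le\max(j+2,4)$ implies $Z_j=O(\ep^{\vartheta+1})$. We obtain successively $Z_j=O(\ep)$ for $j\le8$, $Z_j=O(\ep^2)$ for $j\le6$, and $Z_j=O(\ep^3)$ for $j\le4$. Lemma \ref{red} with $\vartheta=3$ gives \eqref{ode}.
\end{proof}

\begin{proof}[Proof of Lemma \ref{comp}]
The kernel $\Gamma_t$ of $e^{t(1+i\beta)\Delta}$ satisfies $|\Gamma_t(x)|\le Ct^{-N/2}e^{-|x|^2/(4(1+\beta^2)t)}$. Let $\phi(x,t)=e^{-|x-x_1|/\sqrt{1-t}}$. For $t'<t<1$, we have
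\[
\phi(x,t)\le\phi(x',t')e^{|x-x'|/\sqrt{1-t'}},\qquad\int|\Gamma_{t-t'}(x)|e^{|x|/\sqrt{1-t'}}dx\le C .
\]
The difference $V=v-\bar v$ solves $V_t=(1+i\beta)\Delta V+F(v)-F(\bar v)+(1+i\beta)\Delta\bar v$. By Duhamel's formula, $Y(t)=\|\phi V(t)\|_{L^\infty}$ satisfies
\[
Y(t)\le CY(0)+C\int_0^t\Big(\Lambda Y+\|\Delta\bar v\|_{L^\infty}+e^{-R/\sqrt{1-t'}}\|F(v)-F(\bar v)\|_{L^\infty}\Big)dt' .
\]
We conclude by Gronwall's lemma.
\end{proof}

To apply Lemma \ref{comp} from a time $s$ on, we use the solution of \eqref{GL} with data $w(s)$, namely
\begin{equation}\label{defv}
v(x,t)=(1-t)^{-c}\,w\Big(\frac x{\sqrt{1-t}},\,s-\log(1-t)\Big).
\end{equation}

\begin{proof}[Proof of Corollary \ref{propag}]
We apply Lemma \ref{comp} with $s=s_j$, $x_1=y_j$, $R=\infty$ and $\bar v=\kappa e^{i\theta_j}(h_0-t)^{-c}$. Then $v(y_j,t)-\bar v(t)\to0$, locally uniformly for $t<\min(1,h_0)$. Since $|v|\le C(1-t)^{-m}$, this forces $h_0\ge1$. The convergence is the stated one, with $t=1-e^{-\sigma}$.
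\end{proof}

\begin{proof}[Proof of Lemma \ref{outer}]
Let $\sigma>0$, to be chosen, and $t_1=1-e^{-\sigma}$. Fix $s$, write $\ell=\ell(s)$, and compare \eqref{defv} with
\[
\bar v=\kappa e^{i\theta(s)}\big(1-t+P(x/\ell)\big)^{-c},\qquad|\Delta\bar v|\le C_\sigma\ell^{-2}\ \mbox{ for }t\le t_1 .
\]
If $\eta_0$ is small and $S$ is large, depending on $\sigma$, Lemma \ref{comp} with $R=\infty$ and a continuity argument give
\[
\|v-\bar v\|_{L^\infty}\le C_\sigma(\Eg(s)+\ell^{-2})\le1\qquad\mbox{on }[0,t_1].
\]
For $|x_1|\le\rho\ell/2$, the same lemma gives $|(v-\bar v)(x_1,t)|\le C_\sigma(\Eg_\rho(s)+\ell^{-2})$. For $|x_1|\ge\rho\ell/2$, we take $R=\rho\ell/4$. On this ball, $\bar v$, $v$ and hence $\Lambda$ are bounded independently of $\sigma$. Thus
\[
|(v-\bar v)(x_1,t)|\le C_\rho\Eg(s)+C_\sigma\ell^{-2},
\]
with $C_\rho$ independent of $\sigma$.

We return to the similarity variables at time $s'=s-\log(1-t)$. This multiplies the errors by $(1-t)^m$. The function $\bar v$ becomes $e^{i\theta(s)}f(y/\ell(s'))$, exactly if $k\ge2$, and up to $O(1/s)$ if $k=1$. Also, $|\theta(s')-\theta(s)|\le C|(v-\bar v)(0,t)|$. We fix $\sigma$ such that $C_\rho\le e^{m\sigma/2}$, and obtain
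\[
\sup_{[s,s+\sigma]}\Eg\le C(\Eg(s)+\ell^{-2}),\qquad\Eg(s+\sigma)\le e^{-m\sigma/2}\Eg(s)+C(\Eg_\rho(s)+\ell^{-2}).
\]
For large $s$, we have $\ell^{-2}\le\varpi$ and $\varpi(s)\le e^{m\sigma/4}\varpi(s+\sigma)$. The lemma follows by induction.
\end{proof}

\section{Classification}\label{sclass}

In this section, we prove Theorem \ref{th3}. We may assume that $\theta$ is given by \eqref{defA}.

\medskip\noindent\textbf{Step 1: the natural scale.}
Let
\[
R_\eta(s)=\min\Big(e^s,\ \inf\{|y|:\ |w(y,s)-\kappa e^{i\theta(s)}|\ge\eta\}\Big).
\]
This function is lower semicontinuous and tends to infinity. Choose a large $S$ with $R_\eta\ge2$ on $[S,\infty)$, and define
\[
2L(s)=\min_{s'\ge S}R_\eta(s')e^{|s-s'|/20},\qquad\ep=L^{-2}.
\]
Then $L\to\infty$, $|L'/L|\le\frac1{20}$, and \eqref{osc} holds. Let $s^*=s^*(s)$ be a minimizer. The Lipschitz bound on $\log L$ shows that
\begin{equation}\label{contact}
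2L(s^*)=R_\eta(s^*),\qquad L(s')=L(s^*)e^{|s'-s^*|/20}\quad\mbox{for $s'$ between $s^*$ and $s$.}
\end{equation}

By Lemmas \ref{reg} and \ref{improved}, estimates \eqref{der} and \eqref{der2} hold on $[S,\infty)$ with $j_0=n$. Integrating the equations for $H(0,s)-1$ and $\nabla H(0,s)$ from $+\infty$, we see that these quantities are $O(\ep)$ and $O(\ep^{3/2})$. Hence, on $|y|\le L(s)$,
\begin{equation}\label{inner}
H=1+y\cdot Ay+O(\ep),\qquad\psi=\psi(0,s)+O(\ep),\qquad|A|\le C\ep,\qquad|A'|\le C\ep^2 .
\end{equation}

Let $a_1\ge\dots\ge a_N$ be the eigenvalues of $A$. We apply Corollary \ref{propag} at points $|y_j|\le L(s_j)/2$, extracting subsequences. Its first conclusion gives
\begin{equation}\label{pos}
a_N\ge-o(\ep).
\end{equation}
We use its second conclusion from time $s-\sigma$, with $\sigma$ fixed so large that $e^{\sigma/2}L(s-\sigma)\ge2RL(s)$. This gives, for every $R>0$,
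\begin{equation}\label{prof}
\sup_{|y|\le RL(s)}\big|w(y,s)-\kappa e^{i\theta(s)}(1+y\cdot A(s)y)^{-c}\big|\to0 .
\end{equation}

\medskip\noindent\textbf{Step 2: the dichotomy.}
Suppose first that $s^*(s)$ stays bounded along a sequence $s\to\infty$. Then $L\ge C^{-1}e^{s/20}$ along this sequence, and hence for all $s$ by the Lipschitz bound. So $\ep$ is comparable to $e^{-s/10}$. By \eqref{inner}, $A=O(\ep^2)$. Since $\pa_s\psi(0,s)=O(\ep)$, case (a) holds.

From now on, we assume that $s^*(s)\to\infty$. For large $s$, we have $2L(s^*)=R_\eta(s^*)<e^{s^*}$. Therefore \eqref{osc} is an equality at time $s^*$, at some point with $|y|=2L(s^*)$. By \eqref{prof}, $|A(s^*)|\ge C^{-1}\ep(s^*)$. By \eqref{contact} and \eqref{inner}, $|A(s)-A(s^*)|\le C\ep(s^*)^2$ and $\ep(s)\le\ep(s^*)$. In view of \eqref{pos}, we conclude that
\[
\ep,\ |A|\ \mbox{ and }\ a_1\ \mbox{ are comparable for large }s .
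\]
Since $|A'|\le C|A|^2$, Corollary \ref{cred} applies with $|A|$ in place of $\ep$. Thus \eqref{ode} holds.

\medskip\noindent\textbf{Step 3: a better lower bound when $\flat=0$.}
We claim that, if $\flat=0$, then
\begin{equation}\label{pos2}
a_N\ge-\ep^{5/2}\qquad\mbox{for large }s .
\end{equation}
This is needed only to exclude a rank $r<N$ with $K_r=0$. The idea is that a negative eigenvalue would make a nearby point blow up before time $T$.

For $\flat=0$, \eqref{der} and \eqref{der2} give $\nabla^j(\Pg-\alpha\Delta H)=O(\ep^{j/2+2})$ for $j\le3$. Put $Y=H(0,s)-1+\alpha\Delta H(0,s)$. Then
\begin{equation}\label{eqY}
Y'=Y+O(\ep^2),\qquad\pa_s\nabla H(0,s)=\tfrac12\nabla H(0,s)+O(\ep^{5/2}),\qquad A'=O(\ep^2).
\end{equation}
Hence $Y=O(\ep^2)$ and $\nabla H(0,s)=O(\ep^{5/2})$. Moreover, $\nabla^3\Pg=O(\ep^{7/2})$. As $\frac7{20}<\frac12$, \eqref{transp} gives $\nabla^3H=O(\ep^{7/2})$ on $|y|\le L$.

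Suppose that \eqref{pos2} fails along a sequence of times $s_1\to\infty$. In the rest of this step, $\ep$, $L$ and $A$ are evaluated at $s_1$, and $o(1)$ refers to this sequence. Let $y_1$ be an eigenvector for $a_N$ with $|y_1|=L/2$, and let $\zeta=-a_N|y_1|^2$. By \eqref{pos}, $\frac14\ep^{3/2}\le\zeta=o(1)$. Consider the translated solution
\[
\tilde w(y,s)=w(y+y_1e^{(s-s_1)/2},s),
\]
and mark the associated quantities with a tilde. Taylor's formula gives, at time $s_1$,
\[
\tilde Y=-\zeta+O(\ep^2),\qquad\nabla\tilde H(0)=O(\zeta\ep^{1/2}),\qquad\tilde A=A+o(\ep).
\]

Take $\tilde L=\tilde\rho L$, where the constant $\tilde\rho\le\frac14$ is so small that $\kappa|(1+y\cdot Ay)^{-c}-1|\le\eta/2$ for $|y|\le2\tilde L$. Let $s_2=s_1+\log(1/\zeta)$. Let $s_3\le s_2$ be the largest time such that $\tilde w$ satisfies \eqref{osc} on $[s_1,s_3]$ with the constant scale $\tilde L$. By \eqref{prof} and $Ay_1=o(\ep^{1/2})$, we have $s_3\ge s_1+2$.

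Lemmas \ref{reg} and \ref{improved} apply to $\tilde w$ on $[s_1,s_3]$ with $j_0=10$, because their initial bounds are inherited from $w$. So $\tilde w$ satisfies \eqref{eqY} there. We have $s_2-s_1\le C\log(1/\ep)$ and $\zeta e^{(s-s_1)/2}\le\sqrt\zeta$. Integrating \eqref{eqY}, we obtain, for $s\in[s_1,s_3]$ and $|y|\le\tilde L$,
\[
\tilde H=1-\zeta e^{s-s_1}+y\cdot Ay+o(1),\qquad\tilde\psi=\tilde\psi(0,s)+o(1).
\]
The first conclusion of Corollary \ref{propag}, applied at the center, forces $\zeta e^{s_3-s_1}=o(1)$. In particular, $s_3<s_2$. The second conclusion, used from time $s_3-2$, then gives
\[
\tilde w(y,s_3)=\kappa e^{i\tilde\theta(s_3)}(1+y\cdot Ay)^{-c}+o(1)\qquad\mbox{for }|y|\le2\tilde L .
\]
Thus \eqref{osc} is strict at time $s_3$. This contradicts the definition of $s_3$ and proves \eqref{pos2}.

\medskip\noindent\textbf{Step 4: the finite dimensional dynamics.}
The $a_i$ are locally Lipschitz. For almost every $s$, $a_i'$ is an eigenvalue of the compression of $A'$ to the corresponding eigenspace of $A$. Since each $G_j(A)$ is scalar on this eigenspace, \eqref{ode} gives
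\begin{equation}\label{eqa}
a_i'=G^\sharp(\diag(a_1,\dots,a_N))_{ii}+O(a_1^5).
\end{equation}
Let $q_i=a_i/a_1\in[-o(1),1]$. We use the following elementary fact.

\smallskip
$(*)$ Let $\phi>0$ with $\int^\infty\phi=\infty$, and let $\mathcal I$ be an open interval. Assume that, for each compact subinterval of $\mathcal I$, there is $C$ such that $q'\ge\phi/C$ at all large times when $q$ lies in that subinterval. Then $\limsup q\le\inf\mathcal I$ or $\liminf q\ge\sup\mathcal I$.

\smallskip
\emph{Case $\flat\ne0$.} Here $a_i'=-4m\flat a_i^2+O(a_1^3)$. As $a_1$ is positive and tends to zero, we must have $\flat>0$, and then $a_1\sim1/(4m\flat s)$. Moreover, $q_i'=4m\flat a_1\big(q_i(1-q_i)+o(1)\big)$. By $(*)$, each $q_i$ tends to $0$ or to $1$.

\smallskip
\emph{Case $\flat=0$.} Let $Q=\sum q_i$. Here $a_i'=-a_i^2(K_0a_i+J\tr A)+O(a_1^4)$, so that
\begin{equation}\label{eqq}
q_i'=a_1^2\Big(q_i(1-q_i)(K_0q_i+K_0+JQ)+o(1)\Big).
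\end{equation}
Also $\int^\infty a_1^2=\infty$, because $|a_1'|\le Ca_1^3$ and $a_1\to0$. We claim that
\begin{equation}\label{claim}
\liminf\,(K_0+JQ)>0 .
\end{equation}
This is clear if $K_N>0$, since $K_0>0$ and $0\le Q\le N$ for large $s$.

Assume then that $K_N\le0$, so that $J<0$. Let $Q_*=K_0/|J|\in(0,N]$ and $r=\lceil Q_*\rceil$. Then $K_r\le0$. When $Q$ lies in a compact subinterval of $(r-1,Q_*)$, it stays away from the integers, so some $q_i$ stays away from $0$ and $1$. Then \eqref{eqq} gives $Q'\ge a_1^2/C$. By $(*)$, either $\limsup Q\le r-1$, which implies \eqref{claim}, or $\liminf Q\ge Q_*$.

Let us exclude the second possibility. It implies $a_r\ge a_1/C$. Hence $U=\sum_{i\le r}1/a_i$ is well defined and tends to $+\infty$. With $\Sigma=\sum_{i>r}a_i$, equation \eqref{eqa} gives
\[
U'=K_r\sum_{i\le r}a_i+rJ\Sigma-\sum_{i\le r}\frac{G_3(\diag(a_1,\dots,a_N))_{ii}}{a_i^2}+O(a_1^3).
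\]
The third term is $O(a_1^2)$, and $rJ\Sigma\le Ca_1^{5/2}$ by \eqref{pos2}. If $K_r<0$, it follows that $U'<0$ for large $s$.

If $K_r=0$, then $Q_*=r$. Fix a small $\epsilon>0$. At large times where $\Sigma\ge\epsilon a_1$, the term $rJ\Sigma$ dominates and $U'<0$. At large times where $\Sigma\le\epsilon a_1$, the bound $Q\ge r-o(1)$ shows that $\diag(q_i)$ is within $C\epsilon$ of $\diag(I_r,0)$. By Proposition \ref{normal} in dimension $r$, we have $G_3(\diag(I_r,0))=\diag(gI_r,0)$ with $g>0$. The third term is then at most $-\frac g2a_1^2$, and again $U'<0$.

In all cases, $U'<0$ for large $s$, which contradicts $U\to+\infty$. This proves \eqref{claim}.

By \eqref{eqq}, \eqref{claim} and $(*)$, each $q_i$ tends to $0$ or to $1$. Let now $r$ be the number of those which tend to $1$. Then $Q\to r$, and $K_r>0$ by \eqref{claim}. Finally, $a_1'=-(K_r+o(1))a_1^3$, so that $a_1\sim(2K_rs)^{-1/2}$.

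\medskip\noindent\textbf{Step 5: conclusion.}
In both cases, let $\Pi(s)$ be the spectral projector of $A(s)$ on the eigenvalues with $q_i\to1$. These are separated from the others by at least $a_1/2$, and $\Pi(s)$ commutes with $G^\sharp(A)$. By \eqref{ode}, $|\Pi'|\le Ca_1^4\le Cs^{-2}$. Hence $\Pi(s)$ converges to a projector $\Pi$, and $A/a_1\to\Pi$. Estimate \eqref{prof} now gives (b) or (c). This proves Theorem \ref{th3}. \qed

\section{Single point blow-up and final profile}\label{sfinal}

We first show that convergence to a profile determines the blow-up set and the final profile. We use the notation of Lemma \ref{outer}.

\begin{prop}\label{single}
If $\Eg(s)\to0$, then $x_0$ is the only blow-up point, and $u(x,t)\to u^*(x)$ for $x\ne x_0$, with $u^*\in C^2(\R^N\setminus\{x_0\})$. Moreover, uniformly in $|z|=1$,
\[
u^*\big(x_0+e^{-s/2}\ell(s)z\big)\sim\kappa e^{i\theta(s)}\big(e^{-s}P(z)\big)^{-c}\qquad\mbox{as }s\to\infty .
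\]
\end{prop}

\begin{proof}
Let $s$ be large, $\ell=\ell(s)$, and let $v$ be given by \eqref{defv}. We have $|v|\le C(1-t)^{-m}$. For $|x|\ge\ell/4$, $y=x/\sqrt{1-t}$ and $s'=s-\log(1-t)$, we also have $P(y/\ell(s'))\ge C^{-1}(1-t)^{-1/2}$. Hence
\[
|v(x,t)|^{p-1}\le\frac C{\sqrt{1-t}}+\frac{o(1)}{1-t}\qquad\mbox{for }|x|\ge\ell/4,
\]
where $o(1)\to0$ as $s\to\infty$, uniformly in $t$.

Lemma \ref{comp}, with $\bar v=0$ and $R=\ell/4$, gives $|v|\le C(1-t)^{-o(1)}$ for $|x|\ge\ell/2$. In particular, $|v|^{p-1}\le C(1-t)^{-1/2}$ there. We apply the lemma again, for $|x_1|\ge\ell$, with $R=\ell/2$ and
\[
\bar v(t)=\kappa e^{i\theta(s)}\big(1-t+P(x_1/\ell)\big)^{-c}.
\]
Now $\Lambda=C(1-t)^{-1/2}$ is integrable, and we obtain
\[
\sup_{|x_1|\ge\ell,\ 0\le t<1}|v(x_1,t)-\bar v(t)|\le C(\Eg(s)+\ell^{-1})\to0 .
\]
Thus $u$ is bounded on $|x-x_0|\ge e^{-s/2}\ell(s)$, and this radius tends to zero. Parabolic regularity gives the limit $u^*$. Its asymptotics follow by taking $x_1=\ell z$ and letting $t\to1$.
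\end{proof}

\begin{proof}[Proof of Theorem \ref{th4}]
Take $T=e^{-s_0}$ and $x_0=0$, and combine Propositions \ref{flat} and \ref{single}. Note that $P(y/\ell(s))=P(x)/(T-t)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th1}]
Under \eqref{cond}, Proposition \ref{exist} shows that $\Og\ne\emptyset$. Conversely, let $\flat\le0$ and $u_0\in\Og$. Then Theorem \ref{th3} applies.

\emph{Step 1: necessity of \eqref{cond}.} Let $\hat\ell(s)$ be the scale of Definition \ref{defO}, as a function of $s$. We apply Corollary \ref{propag} at points with $|y|=e^{-\sigma/2}\hat\ell(s)$, where $\sigma\in[0,1]$. It shows that $|w(y,s+\sigma)|\to p^{-m}$ for $|y|=\hat\ell(s)$. Comparing with Definition \ref{defO} at time $s+\sigma$, we get $\hat\ell(s+\sigma)/\hat\ell(s)\to1$, uniformly in $\sigma\in[0,1]$.

Therefore $\hat\ell=e^{o(s)}$, which excludes (a). As $\flat\le0$, we are in case (c). The profile in Definition \ref{defO} is radial, so $\Pi=I$. Hence $\flat=0$, $K_N>0$ and $\hat\ell^2\sim\sqrt s/b$. In the notation of Subsection \ref{scrit}, this means that $\Eg(s)\to0$.

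\emph{Step 2: the sharp estimates.} Lemmas \ref{reg} and \ref{improved} apply for large $s$, with $L=3\rho\ell$ and $j_0=n$. So does Corollary \ref{cred}, with $\ep=s^{-1/2}$. By interpolation, $B\to0$. By \eqref{ode} and \eqref{lin},
\[
sB'=-\mathcal MB+ga_*^4s^{-1/2}I+O\big(|B|^2+|B|s^{-1/2}+s^{-1}\big).
\]
The eigenvalues of $\mathcal M$ are larger than $\frac12$, so $|B|\le Cs^{-1/2}$. Estimate \eqref{Erho} holds as before, and Lemma \ref{outer} gives $\Eg\le Cs^{-1/2}$. Since $f=(p-1)^{im\delta}\varphi_0$, this is \eqref{profile}, with $\Theta=\theta+m\delta\log(p-1)$. We have also shown that
\begin{equation}\label{late}
w(s)\mbox{ is $M$-prepared at time $s$ for all large $s$, with $M$ independent of $s$.}
\end{equation}

\emph{Step 3: the phase.} Taking the trace of the equation for $B$, we get $(s\tr B)'=Nga_*^4s^{-1/2}+O(1/s)$. Hence
\[
\tr A=Na_*s^{-1/2}+2Nga_*^4s^{-1}+O(s^{-3/2}\log s).
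\]
By \eqref{ode}, $\pa_s\psi(0,s)=-2D\beta\tr A+\omega a_*^2/s+O(s^{-3/2})$. By \eqref{defA}, $\theta=m\psi(0,s)+O(s^{-1/2})$. Integrating and recalling \eqref{mu}, we obtain the expansion of $\Theta$.

\emph{Step 4: the final profile.} Proposition \ref{single} gives single point blow-up and the existence of $u^*$. If $|x|=e^{-s/2}s^{1/4}$, then $s=2|\log|x||+O(\log s)$ and $e^{-s}a_*=a_*|x|^2/\sqrt s$. This gives (ii).
\end{proof}

\begin{rem}\label{optimal}
In Step 2, $Z_0=O(1/s)$, so $H(0,s)=1-2\alpha Na_*s^{-1/2}+O(1/s)$. On the critical curve, $\alpha=D/(p+1)>0$. Therefore $|w(0,s)|-\kappa$ is exactly of order $s^{-1/2}$, and no choice of phase improves \eqref{profile}.
\end{rem}

\begin{proof}[Proof of Theorem \ref{th2}]
Let $u_0\in\Og$. Take $t_1$ close to $T$, and let $s_0=-\log(T-t_1)$. If $\tilde u_0$ is close enough to $u_0$ in $L^\infty$, then its solution $\tilde u$ exists up to time $t_1$. The function
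\[
\tilde w^0(y)=(T-t_1)^c\,\tilde u(x_0+\sqrt{T-t_1}\,y,t_1)
\]
is close to $w(s_0)$ in $L^\infty$, and in $C^n(|y|\le3\rho\ell(s_0))$. By \eqref{late}, it is $2M$-prepared at time $s_0$. By Proposition \ref{exist} and the invariances of \eqref{GL}, $\tilde u_0\in\Og$. Its blow-up time and its unique blow-up point satisfy $|\tilde T-T|\le T-t_1$ and $|\tilde x_0-x_0|\le\sqrt{T-t_1}$. Since $t_1$ is arbitrarily close to $T$, continuity follows.
\end{proof}

\appendix
\section{Details of the expansion at third order}\label{app}

We complete the proof of Proposition \ref{normal}. Let $\flat=0$ and $A=aI$, and write $n=N/2$ in this appendix. Put
\[
H_j=(4a)^jh_j(\xi),\qquad\psi_j=(4a)^j\phi_j(\xi),\qquad G_j=a(4a)^jg_jI,\qquad\Omega_j=(4a)^j\omega_j,
\]
so that $g=64g_3$ and $\omega=16\omega_2$. On functions of $\xi$, we have $\Delta=4a\Dg$ with $\Dg=\xi\pa_\xi^2+n\pa_\xi$, and $\nabla\phi\cdot\nabla\tilde\phi=4a\xi\phi'\tilde\phi'$.

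\emph{First order.} We know that $g_1=0$, $h_1=-\alpha n$ and
\[
\phi_1'=D\Big(\frac{\beta n}h+\frac\gamma{h^2}\Big)=\sum_{j\geq 0}d_j\xi^j,\qquad d_j=(-1)^jD\big(\beta n+(j+1)\gamma\big).
\]
Thus $\Dg\phi_1=nd_0+(n+1)d_1\xi+(n+2)d_2\xi^2+\cdots$.

\emph{Second order.} The equations are
\begin{align*}
g_2\xi+\xi h_2'-h_2&=\beta h\Dg\phi_1-2(\gamma-\beta)\xi\phi_1',\\
\omega_2+\xi\phi_2'&=\alpha nD\Big(-\frac{\beta n}{h^2}+\frac{2\gamma\xi}{h^3}\Big)+(2-\alpha)\Dg\phi_1-2mD\frac{\xi\phi_1'}h .
\end{align*}
Let $\varkappa=\beta n-2(\gamma-\beta)$. Let $e_*$ be the coefficient of $\xi^2$ in $h_2$, and write $\phi_2'=e_0+e_1\xi+\cdots$. Identifying coefficients, we find
\begin{align*}
g_2&=\varkappa d_0+\beta(n+1)d_1=-K_N/16,\\
e_*&=(\varkappa+\beta)d_1+\beta(n+2)d_2=2D\gamma^2-g_2,\\
\omega_2&=n\big((2-\alpha)d_0-\alpha nD\beta\big),\\
e_0&=2(\alpha n-mD)d_0+(2-\alpha)(n+1)d_1,\\
e_1&=3\alpha nd_1+(2-\alpha)(n+2)d_2+2mD(d_0-d_1).
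\end{align*}

\emph{Third order.} The amplitude equation is
\[
g_3\xi+\xi h_3'-h_3+g_2h_1=\alpha\Dg h_2+\beta h\Dg\phi_2+\beta h_1\Dg\phi_1-2(\gamma-\beta)\xi\phi_2'+m\xi h(\phi_1')^2 .
\]
The coefficient of $\xi$ gives
\begin{equation}\label{g3}
g_3=2\alpha(n+1)e_*+\varkappa e_0+\beta(n+1)(e_1-\alpha nd_1)+md_0^2 .
\end{equation}
Together with the formula for $\omega_2$, this makes $\mu$ in \eqref{mu} explicit.

\emph{The endpoint $K_N=0$.} Now $e_*=2D\gamma^2$, $\varkappa d_0=-\beta(n+1)d_1$ and $\varkappa d_1+\beta(n+2)d_2=e_*-\beta d_1$. Substituting in \eqref{g3}, we get
\[
g_3=(n+1)\Big[2(2+\alpha)D\gamma^2+(\alpha-2)\beta d_1+2mD\beta d_0\Big]+md_0^2 .
\]
By \eqref{tau}, $\beta=-\tau\gamma$ with $\tau>0$ and $n\tau(\tau+3)=2$. Hence
\[
d_0=D\gamma\,\frac{\tau+1}{\tau+3},\qquad d_1=-2D\gamma\,\frac{\tau+2}{\tau+3},\qquad n+1=\frac{(\tau+1)(\tau+2)}{\tau(\tau+3)},
\]
and
\[
\frac{(\tau+3)g_3}{(n+1)D\gamma^2}=2(2+\alpha)(\tau+3)+2(\alpha-2)\tau(\tau+2)-mD\tau\,\frac{(\tau+1)(2\tau+3)}{\tau+2}.
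\]
The condition $\flat=0$ reads $D=(p+1)\alpha$. With \eqref{tau}, it gives $\tau(1+m\alpha)=\alpha-1$, and therefore $mD\tau=\alpha(\tau+2)-2(\tau+1)$. We finally obtain
\[
g_3=(n+1)D\gamma^2\Big(\alpha+\frac{2(\tau^2+10\tau+15)}{(\tau+2)(\tau+3)}\Big)>0 ,
\]
since $\alpha>0$, $\tau>0$ and $\gamma\neq0$. \qed

\end{document}
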